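\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper, margin=2.9cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}
\title[Euler--MacLaurin formula on piecewise smooth domains]{Euler--MacLaurin summation formula on almost every piecewise smooth domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P21, 65B15, 42B20}
\keywords{Euler--MacLaurin summation formula, lattice points, vanishing curvature}

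\begin{abstract}
We prove that, for almost every piecewise smooth domain $\Omega\subset\R^d$, the number of integer points in $\tau\Omega$ is $\tau^d|\Omega|+O(\tau^{(d-1)/2+\eta})$ for every $\eta>0$, as the real parameter $\tau$ tends to infinity. The domain need not be convex, the curvature of its boundary may vanish, and edges and corners are allowed. The exponent is optimal. When the domain is cut by an integer polytope, the weighted Riemann sums have an Euler--MacLaurin expansion with a remainder of the corresponding size. The proof combines multilinear orthogonality with a maximal inequality for degenerate oscillatory integrals, which takes the place of the method of stationary phase.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to carry the Euler--MacLaurin summation formula from polytopes to domains with curved faces, with the best possible exponent in the remainder and with no hypothesis on the curvature. We start from what is known for polytopes. Throughout, $d\geq2$, and an integer simplex is a simplex with vertices in $\Z^d$.

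\begin{definition}
The normalized solid angle $\omega_E(y)$ of a measurable set $E\subseteq\R^d$ at $y$ is the limit of $|E\cap B(y,r)|/|B(y,r)|$ as $r\to0+$. When it exists on the support of $f$, the weighted Riemann sums of $f$ are
\[
S_N(f,E)=N^{-d}\sum_{n\in\Z^d}\omega_E(n/N)f(n/N),\qquad N=1,2,\ldots
\]
\end{definition}

\begin{theorem}[Brandolini, Colzani, Gariboldi, Gigante and Monguzzi \cite{BCGGM}]\label{thm:flat}
Let $\cP$ be a $d$-dimensional integer simplex. There are linear functionals $\gamma_j$ such that, for every integer $r\geq1$ and every smooth $f$,
\[
\Big|S_N(f,\cP)-\int_{\cP}f-\sum_{0<j\leq r/2}\gamma_j(f)N^{-2j}\Big|\leq c(\cP,r)\|f\|_{C^{r+1}}N^{-r-1}.
\]
Each $\gamma_j(f)$ is a finite linear combination of integrals $\int_E\partial^\alpha f$ over faces $E$ of $\cP$.
\end{theorem}

This is contained in Theorems 9 and 36 of \cite{BCGGM}; for the last sentence see Appendix A.

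For a curved domain $\Omega$, already the case $f=1$ is the classical lattice point problem. The boundary of $\tau\Omega$ meets about $\tau^{d-1}$ unit cells, and square root cancellation suggests an error of about $\tau^{(d-1)/2}$. For the disc this is Hardy's conjecture. The prediction fails for particular domains, such as balls in dimension $d\geq4$, or domains having a very flat point with a rational normal. Hence a general statement can only concern typical domains. The following definition says what we mean by this.

\begin{definition}
Let $U\subseteq\R^d$ be open and let $F=(F_1,\ldots,F_k)$ be a random element of $C^\infty(U,\R^k)$. Write $j^DF(y)=(\partial^\alpha F(y))_{|\alpha|\leq D}$. We call $F$ nondegenerate of order $D$ if for every compact $Q\subset U$ there is a constant $c$ such that
\[
\mathbb P\big(j^DF(y)\in E\big)\leq c|E|
\]
for all $y\in Q$ and all Borel sets $E$. The domain associated with $F$ is
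\[
\Omega=\{y\in U:\ F_1(y)\leq0,\ldots,F_k(y)\leq0\}.
\]
\end{definition}

The condition involves one point at a time, and it requires no independence between different parts of the boundary. Our main result is the following.

\begin{theorem}\label{thm:main}
For every $\eta>0$ there is an integer $D=D(d,\eta)$ with the following property. If $F$ is nondegenerate of order $D$ then, almost surely, for every $f\in C_c^\infty(U)$,
\[
\sum_{n\in\Z^d\cap\tau\Omega}f(n/\tau)=\tau^d\int_\Omega f(y)\,dy+O\big(\tau^{(d-1)/2+\eta}\big)
\]
as $\tau\to+\infty$ through the real numbers. The implied constant depends on $F$ and $f$.
\end{theorem}

Two concrete cases are given in the next corollary.

\begin{corollary}\label{cor}
(i) Let $F^0\in C^\infty(U,\R^k)$ be arbitrary. Let $\sigma_\alpha>0$ satisfy $\sum_\alpha\sigma_\alpha R^{|\alpha|}<\infty$ for all $R>0$, let $X_\alpha$ be independent and uniformly distributed in $[-1,1]^k$, and set
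\[
F(y)=F^0(y)+\sum_{\alpha\in\mathbb N^d}\sigma_\alpha X_\alpha y^\alpha.
\]
Almost surely, if $\Omega$ is compact then, for every $\eta>0$,
\begin{equation}\label{eq:count}
\#(\Z^d\cap\tau\Omega)=\tau^d|\Omega|+O\big(\tau^{(d-1)/2+\eta}\big).
\end{equation}

(ii) Let $\eta>0$ and $D\geq D(d,\eta)$. Then \eqref{eq:count} holds for Lebesgue almost every $k$-tuple of polynomials of degree at most $D$ which defines a compact set $\Omega$.
\end{corollary}

The numbers $\sigma_\alpha$ may be as small as one likes. Thus \eqref{eq:count} holds for almost every small analytic perturbation of any compact smooth domain, whatever its topology, and of any convex polytope. On the boundary of a solid torus, for instance, the Gaussian curvature vanishes somewhere after every such perturbation.

The exponent cannot be lowered. Indeed, small perturbations of a ball are analytic convex bodies with positive curvature, and for these Hlawka \cite{Hl} proved that the error is not $o(\tau^{(d-1)/2})$. By results of Nowak (see \cite[Section 3]{IKKN}) one cannot even take $\eta=0$.

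When some of the faces are flat and rational, the terms of Theorem \ref{thm:flat} reappear.

\begin{theorem}\label{thm:EM}
Under the hypotheses of Theorem \ref{thm:main}, the following holds almost surely. Let $\cP$ be a finite union of $d$-dimensional integer simplices with disjoint interiors, and let $f\in C_c^\infty(U)$. Then there are numbers $\gamma_j$ such that
\[
S_N(f,\cP\cap\Omega)=\int_{\cP\cap\Omega}f(y)\,dy+\sum_{0<j<(d+1)/4}\gamma_jN^{-2j}+O\big(N^{-(d+1)/2+\eta}\big).
\]
\end{theorem}

As in \cite{BCGGM}, extrapolation turns the expansion into a quadrature rule.

\begin{theorem}\label{thm:quad}
In the setting of Theorem \ref{thm:EM}, let $J$ be the largest integer less than $(d+1)/4$, and let $c_0,\ldots,c_J$ solve $\sum_ic_i=1$ and $\sum_ic_i4^{-ij}=0$ for $1\leq j\leq J$. Then
\[
\int_{\cP\cap\Omega}f(y)\,dy=\sum_{i=0}^Jc_iS_{2^iN}(f,\cP\cap\Omega)+O\big(N^{-(d+1)/2+\eta}\big).
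\]
\end{theorem}

Let us compare these results with earlier ones. For other Euler--MacLaurin formulas on polytopes see \cite{BV,BCRT,KSW}. For the very large literature on curved domains we refer to the survey \cite{IKKN}, and we mention only what is closest to our subject.

For convex bodies with positive curvature, Hlawka \cite{Hl} bounded the error in \eqref{eq:count} by $O(\tau^{d-2+2/(d+1)})$. Huxley \cite{Hu} reached the exponent $131/208$ in the plane, and Guo \cite{Guo1} reached $d-2+1/d+O(d^{-2})$ in high dimension. For recent work on the disc and the three-dimensional ball see \cite{CGZZ,BK}. Jarn\'{\i}k \cite{Ja} obtained the exponent $d/2+\eta$ for almost all ellipsoids with axes parallel to the coordinate axes, when $d\geq4$.

If the curvature vanishes, the Fourier transform of $\chi_\Omega$ decays more slowly in certain directions, and even Hlawka's bound may fail. Randol \cite{Ra} and Colin de Verdi\`ere \cite{CdV} recovered that bound for almost every rotation of suitable domains. The result of \cite{CdV} covers generic smooth domains when $d\leq7$, the restriction coming from the classification of singularities. Guo \cite{Guo2} slightly improved the exponent for almost every rotation of a convex body of finite type. For arbitrary smooth domains, Varchenko \cite{Va} proved Hlawka's bound on average over rotations.

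The exponent $(d-1)/2$ is known in mean square: over translations for ovals \cite{Ke}, over rotations and translations for arbitrary smooth domains \cite{Va}, and over certain families of ellipsoids \cite{HIW}. See also \cite{ISS,Sch}. Such estimates treat one dilation at a time, or average over dilations. Theorem \ref{thm:main} controls all the dilates of one domain, in every dimension and whatever the singularities of its Gauss map. On the other hand, it says nothing about a prescribed domain such as the disc, and we do not obtain uniformity with respect to translations.

\medskip

Our proof uses no asymptotic formula for $\widehat{\chi_\Omega}$. A corner is a superposition of single hypersurfaces, and on a small cube a hypersurface is the graph of a random polynomial. We split the resulting exponential sum by the method of Bourgain and Guth \cite{BG}. Separated pieces satisfy a multilinear orthogonality relation, in the spirit of \cite{Fe,GGPRY}, which bounds them by square functions. The main point is to estimate these square functions on all small cubes and for all dilations at once, without curvature. A variance computation does this for one dilation. A maximal inequality, which rests on o-minimality, then gives all the dilations at almost no cost. The idea of applying o-minimality to the distribution function of a phase comes from Basu, Guo, Zhang and Zorin-Kranich \cite{BGZZ}.

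We fix some notation. We write $e(t)=e^{2\pi it}$ and $\widehat f(\xi)=\int f(x)e(-\xi\cdot x)\,dx$, and we set
\[
s=d-1,\qquad 0<\eps\leq1/10,\qquad D=\lceil 10d/\eps^2\rceil.
\]
The number $\eps$ is chosen in terms of $\eta$ at the very end. The dilation $\tau$ is of the size of a large parameter $T$; note that $T^{-\eps D}\leq T^{-10d/\eps}\leq T^{-100d}$. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $d$, $\eps$ and on data declared to be fixed. We write $X\lessapprox Y$ if $X\lesssim T^{C\eps}Y$, where $C$ depends \emph{only on} $d$.

Section \ref{sec:max} contains the maximal inequality. In Section \ref{sec:sums} we estimate the exponential sums attached to one hypersurface. In Section \ref{sec:reg} we treat the corners and replace $\chi_\Omega$ by a smooth function. The results stated above are deduced in Section \ref{sec:proofs}. Appendix A collects some known facts that we use.

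\section{Oscillatory integrals and a maximal inequality}\label{sec:max}

The next lemma says that an oscillatory integral with polynomial phase cannot be much larger than its quadratic mean in the parameter. Nothing is assumed about the critical points or the size of the coefficients.

\begin{lemma}\label{lem:max}
Fix a real, bounded, compactly supported semialgebraic function $q$ on $\R^s$ and a positive integer $R$. For all real polynomials $\phi_1,\ldots,\phi_R$ of degree at most $D$, the function $h(\tau)=\sum_j\int q(u)e(\tau\phi_j(u))\,du$ satisfies
\[
\sup_{T\leq\tau\leq2T}|h(\tau)|\lesssim\Big(T^{\eps-1}\int_{T/2}^{4T}|h(\tau)|^2d\tau\Big)^{1/2}+T^{-10d},
\]
with a constant independent of the polynomials.
\end{lemma}

\begin{proof}
Let $V(z)=\sum_j\int_{\{\phi_j\leq z\}}q(u)\,du$, so that $|V|\lesssim1$ and $h(\tau)=\int e(\tau z)\,dV(z)$. By Lemma \ref{lem:omin} in Appendix A there is a nonempty set $Z\subset\R$ with $\#Z\lesssim1$ such that, on each component of $\R\setminus Z$, the function $V$ is of class $C^{D+1}$ and $V',\ldots,V^{(D+1)}$ have constant sign. In particular $|V^{(j)}|$ is monotone there for $1\leq j\leq D$.

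Let $\Delta=\Delta(z)=\operatorname{dist}(z,Z)>0$. On one of the intervals $[z-\Delta/2,z]$ and $[z,z+\Delta/2]$ we have $|V^{(j)}|\geq|V^{(j)}(z)|$. The mean value theorem for the $j$-th finite difference of $V$ with step $\Delta/(2j)$ on that interval gives
\[
|V^{(j)}(z)|\lesssim\Delta^{-j},\qquad 0\leq j\leq D.
\]
Let $p_z$ be the Taylor polynomial of $V$ at $z$ of degree $D-1$. Then
\begin{equation}\label{eq:taylor}
|V(y)-p_z(y)|\lesssim(|y-z|/\Delta)^D\qquad\text{for all }y\in\R.
\end{equation}
For $|y-z|\leq\Delta/2$ this is Taylor's formula. Otherwise one bounds $V$ and each term of $p_z$ separately.

Take $\chi\in C_c^\infty((1/2,4))$ with $\chi=1$ on $[1,2]$, and let $h_T(\tau)=\chi(\tau/T)h(\tau)$. Then
\[
\widehat{h_T}(z)=\int T\widehat\chi(T(z-y))\,dV(y)=\int T^2(\widehat\chi)'(T(z-y))V(y)\,dy.
\]
Since $\chi$ vanishes near $0$, the function $(\widehat\chi)'$ is orthogonal to all polynomials. We may therefore replace $V$ with $V-p_z$, and \eqref{eq:taylor} gives $|\widehat{h_T}(z)|\lesssim T(T\Delta(z))^{-D}$. Hence the integral of $|\widehat{h_T}|$ over $\{\Delta\geq T^{\eps-1}\}$ is $O(T^{-\eps(D-1)})$. The complementary set has measure $O(T^{\eps-1})$, and there we use the Cauchy--Schwarz inequality and Plancherel's theorem. The lemma follows from $\|h_T\|_\infty\leq\|\widehat{h_T}\|_1$.
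\end{proof}

\section{The exponential sums attached to a hypersurface}\label{sec:sums}

We first consider the graph of a polynomial with uniformly distributed coefficients, and then reduce the general case to this one.

\subsection{Polynomial graphs}
Fix $R\geq1$. Let $\cV$ be the space of real polynomials on $\R^s$ of degree at most $D$, with the Euclidean norm and Lebesgue measure given by the coefficients, and let $\cB=\{g\in\cV:\|g\|\leq R\}$.

Let $w$ be the convolution of $D+2$ copies of $\chi_{[0,1]^s}$. For a dyadic cube $I=x_I+[0,\ell]^s$ set $w_I(x)=w((x-x_I)/\ell)$, and let $I^*=x_I+[0,(D+2)\ell]^s$ be its support. The function $w$ is nonnegative, semialgebraic and of class $C^D$, and the $w_I$ of a given side sum to $1$. Moreover, for every dyadic $\delta\leq\ell$,
\begin{equation}\label{eq:refine}
w_I=\sum_Jc_{I,J}w_J,\qquad0\leq c_{I,J}\leq1,
\end{equation}
where $J$ runs over the dyadic cubes of side $\delta$ with $J^*\subseteq I^*$. See Appendix A.

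Let $\ell_0$ be the largest dyadic number not exceeding $T^{-\eps}$. All estimates in this subsection are uniform in the following data:
\begin{itemize}
\item a dyadic cube $I_0$ of side $\ell_0$ with $|x_{I_0}|\leq R$, and a monomial $q_0(x)=((x-x_{I_0})/\ell_0)^{\alpha_0}$ with $|\alpha_0|<D$;
\item a vector $\beta\in\R^s$ and a number $K$ with $T^{-\eps}\leq K\leq T^{3d}$;
\item a subset $\cM$ of a translate of $\Z$, with $K/R\leq|m|\leq RK$ for $m\in\cM$.
\end{itemize}
Thus $\#\cM\lesssim1+K\lessapprox K$. We consider only dyadic cubes $I$ with $I^*\subseteq I_0^*$. For $g\in\cV$ write $e_m(n)=e(m\tau g(n/\tau)+\beta\cdot n)$ and
\[
W_{m,I}(g,\tau)=\sum_{n\in\Z^s}(q_0w_I)(n/\tau)\,e_m(n),\qquad W_I=\sum_{m\in\cM}W_{m,I}.
\]

\begin{proposition}\label{prop:model}
We have
\[
\int_{\cB}\ \sup_{T\leq\tau\leq2T}|W_{I_0}(g,\tau)|\,dg\lessapprox KT^{s/2}.
\]
\end{proposition}

The proof uses square functions which are stable under small changes of $g$.

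\begin{definition}
For a cube $J$ of side $\delta$, let $\mathcal A_J$ be the set of complex $q\in C^D(J^*)$ with $|\partial^\alpha q|\leq(T^\eps\delta)^{-|\alpha|}$ for $|\alpha|\leq D$. Set
\[
E_{m,J}(g,\tau)=\sup_{q\in\mathcal A_J}\Big|\sum_{n\in\Z^s}(qw_J)(n/\tau)\,e_m(n)\Big|,\qquad
G_{I,\delta}=1+\sum_{m\in\cM}\sum_JE_{m,J}^2,
\]
where $J$ runs over the cubes of side $\delta$ with $J^*\subseteq I^*$.
\end{definition}

If $\delta\leq T^{-\eps}\ell_0$, then a fixed multiple of $q_0$ belongs to $\mathcal A_J$, so that
\begin{equation}\label{eq:WE}
|W_{m,J}|\lesssim E_{m,J}.
\end{equation}

\begin{lemma}\label{lem:square}
Let $\delta\leq\ell\leq\ell_0$ be dyadic numbers with $\ell\geq1/T$ and $K\delta\leq1$. Then, with the maximum taken over the cubes $I$ of side $\ell$,
\[
\int_{\cB}\max_I\sup_{T\leq\tau\leq2T}G_{I,\delta}(g,\tau)\,dg\lessapprox Y_\ell,\qquad Y_\ell:=KT^s(\ell^s+K^{-s/2}).
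\]
\end{lemma}

\begin{proof}
Since $\#\cM\lessapprox K$ and $1\lessapprox Y_\ell$, it suffices to show that, for each $m\in\cM$,
\begin{equation}\label{eq:onem}
\int_{\cB}\max_I\sup_{T\leq\tau\leq2T}\sum_{J^*\subseteq I^*}E_{m,J}^2\,dg\lessapprox T^s(\ell^s+K^{-s/2}).
\end{equation}
If $\delta\leq T^{\eps-1}$, each $J^*$ contains $\lessapprox1$ points $n/\tau$, and each point lies in $O(1)$ sets $J^*$. The sum is then $\lessapprox(T\ell)^s$ for all $g$ and $\tau$. So assume $\delta>T^{\eps-1}$. There are $O(T^s)$ cubes $J$.

\emph{Removal of the supremum.} Let $X_{J,\alpha}$ be the sum in the definition of $E_{m,J}$ with $q(x)=((x-x_J)/\delta)^\alpha$. By Taylor's formula,
\[
E_{m,J}\lesssim\sum_{|\alpha|<D}|X_{J,\alpha}|+T^{s-\eps D}.
\]
By the Poisson summation formula,
\[
X_{J,\alpha}=(\tau\delta)^s\sum_{\nu\in\Z^s}\int u^\alpha w(u)e(\tau\phi_\nu(u))\,du,
\]
where $\phi_\nu(u)=mg(x_J+\delta u)+(\beta-\nu)\cdot(x_J+\delta u)$ does not depend on $\tau$. Let $g\in\cB$ and $\nu_0=m\nabla g(x_J)+\beta$. Since $K\delta\leq1$, on the support of $w$ we have $\delta^{-1}\nabla\phi_\nu=\nu_0-\nu+O(1)$, and the higher derivatives of $\delta^{-1}\phi_\nu$ are $O(1)$. If $|\nu-\nu_0|$ exceeds a suitable constant and $T/2\leq\tau\leq4T$, integration by parts bounds the integral by $O((T\delta|\nu-\nu_0|)^{-D})$. These terms contribute $O(T^{s-\eps D})$ in total. Lemma \ref{lem:max} applies to the $O(1)$ remaining terms and gives
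\[
\sup_{T\leq\tau\leq2T}|X_{J,\alpha}|^2\lesssim T^{\eps-1}\int_{T/2}^{4T}|X_{J,\alpha}|^2d\tau+T^{-s}.
\]
It is therefore enough to prove \eqref{eq:onem} with $|X_{J,\alpha}|$ in place of $E_{m,J}$, for one $\alpha$ and one $\tau\in[T/2,4T]$.

\emph{The variance.} Expanding the squares and separating the diagonal,
\[
\sum_{J^*\subseteq I^*}|X_{J,\alpha}|^2=O((T\ell)^s)+Z_I(g),\qquad Z_I(g)=\sum_{n_1\neq n_2}\kappa_I(n_1,n_2)e_m(n_1)\overline{e_m(n_2)}.
\]
The coefficients $\kappa_I$ are bounded and independent of $g$. They vanish unless $n_1,n_2\in\tau I^*$ and $|n_1-n_2|\lesssim T\delta$.

If $g=\sum g_\gamma x^\gamma$, then $m\tau g(n/\tau)=\sum g_\gamma m\tau^{1-|\gamma|}n^\gamma$. We majorize $\chi_{\cB}$ by a product of functions of the single coefficients. For $|\gamma|=1$ we take the characteristic function of an interval containing $[-R,R]$ whose length is $O(T^\eps)$ and is an integer multiple of $1/|m|$. For the other $\gamma$ we take a fixed nonnegative integrable majorant of $\chi_{[-R,R]}$ with compactly supported Fourier transform. The integral of $e_m(n_1)\overline{e_m(n_2)e_m(n_3)}e_m(n_4)$ against this product is $\lessapprox1$. The linear coefficients show that it vanishes unless
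\[
n_1=n_4+v+v',\qquad n_2=n_4+v',\qquad n_3=n_4+v
\]
for some $v,v'\in\Z^s$. The quadratic coefficients then require $|v_iv_j'+v_jv_i'|\lesssim T/K$ for all $i,j$. The sum of the squares of these numbers is at least $2|v|^2|v'|^2$, so that $|v||v'|\lesssim T/K$. Also $0<|v|\lesssim T\delta\leq T/K$. Each quadruple occurs for $O(1)$ cubes $I$, and hence
\[
\sum_I\int_{\cB}|Z_I|^2dg\lessapprox T^s\sum_{0<|v|\lesssim T/K}\Big(\frac{T}{K|v|}\Big)^s\lessapprox T^{2s}K^{-s}.
\]
Since $\max_I|Z_I|\leq(\sum_I|Z_I|^2)^{1/2}$, the Cauchy--Schwarz inequality completes the proof.
\end{proof}

Next we show that the sums over separated cubes behave like independent random variables. Fix a power of two $B$ with $B^\eps\geq(2D+5)^s/\eps$. The \emph{children} of a cube $I$ of side $\ell$ are the cubes $I'$ of side $\ell/B$ with $(I')^*\subseteq I^*$. Two children are \emph{separated} if their supports are at distance at least $\ell/B$. Each child fails to be separated from at most $(2D+5)^s$ children.

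Set $\ell_*=\min(K,T)^{-1/2}$. For $\ell_*\leq\ell\leq\ell_0$, let $A=A(\ell)$ be the least positive integer with $T\ell^{2A-1}<1$. Then $2\leq A\leq1/\eps$, and in particular $2A-1\leq D$. For $1\leq a\leq A$ put
\[
r_a=\min(1,T\ell^{2a-1}),
\]
and let $\delta_a$ be the largest dyadic number not exceeding $T^{-\eps}K^{-1}\min(1,\ell/r_a)$. We have
\begin{equation}\label{eq:params}
\begin{gathered}
r_1=\cdots=r_{A-1}=1,\qquad r_A\geq\ell^2\geq1/K,\\
T^{-4d}\leq\delta_1\leq\cdots\leq\delta_A\leq T^{-\eps}\ell^2.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:multi}
Let $I$ have side $\ell\in[\ell_*,\ell_0]$ and let $I_1,\ldots,I_A$ be pairwise separated children of $I$. For every $\tau\in[T,2T]$,
\[
\int_{\cB}\prod_{a=1}^A\frac{|W_{I_a}(g,\tau)|^2}{G_{I,\delta_a}(g,\tau)}\,dg\lesssim T^{s\eps A}\,r_A^{-1}\max(1,\ell/r_A)^s.
\]
\end{lemma}

\begin{proof}
We omit $\tau$ from the notation. For $0\leq a\leq A$ let
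\[
\rho_a(g)=(1+\|g\|)^{-\dim\cV-1}\prod_{i\leq a}G_{I,\delta_i}(g)^{-1},\qquad
\mathcal J_a=\int_{\cV}\prod_{i\leq a}|W_{I_i}|^2\rho_a\,dg.
\]
Since $\mathcal J_0\lesssim1$, it suffices to show that, for $1\leq a\leq A$,
\begin{equation}\label{eq:step}
\mathcal J_a\lesssim L_a\mathcal J_{a-1},\qquad L_a:=T^{s\eps}r_a^{-1}\max(1,\ell/r_a)^s.
\end{equation}

\emph{The weight varies slowly.} For a real vector $b=(b_\alpha)_{|\alpha|\leq2a-1}$ set
\[
p_b(x)=\frac{r_a}{\tau}\sum_\alpha b_\alpha\Big(\frac{x-x_I}{\ell}\Big)^\alpha\in\cV.
\]
Since $r_a\leq T\ell^{2a-1}$, we have $\|p_b\|\lesssim|b|$. Since $Kr_a\geq1$, the derivatives of order $j\leq D$ of $e(m\tau p_b(x))$ on $I^*$ are $\lesssim(1+|b|)^j(Kr_a/\ell)^j$. Moreover $Kr_a/\ell\leq(T^\eps\delta_i)^{-1}$ for $i\leq a$. So, if $J$ has side $\delta_i$ and $J^*\subseteq I^*$, multiplication by $e(m\tau p_b)$ maps $\mathcal A_J$ into $O((1+|b|)^D)\,\mathcal A_J$. Therefore
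\[
G_{I,\delta_i}(g+p_b)\lesssim(1+|b|)^{2D}G_{I,\delta_i}(g),\qquad g\in\cV,\quad i\leq a.
\]
Using this also with $-b$, we see that $\rho_a(g+p_b)/\rho_a(g)$ and its reciprocal are bounded by a fixed polynomial in $|b|$. Let $\Phi\geq0$ be a nonzero Schwartz function with $\widehat\Phi$ supported in the unit ball. It follows that
\[
\widetilde\rho_a(g):=\int\rho_a(g+p_b)\Phi(b)\,db\asymp\rho_a(g).
\]
If $\mathcal L$ is a real linear functional on $\cV$, then
\begin{equation}\label{eq:spectrum}
\int e(\mathcal L(g))\widetilde\rho_a(g)\,dg=\int e(\mathcal L(g))\rho_a(g)\,dg\int e(-\mathcal L(p_b))\Phi(b)\,db.
\end{equation}

\emph{Orthogonality.} Let $\Pi=\prod_{i<a}W_{I_i}$. By \eqref{eq:refine}, $W_{I_a}=\sum_{m,J}c_{I_a,J}W_{m,J}$, with $J$ of side $\delta_a$ and $J^*\subseteq I_a^*$. The inner product of $W_{m,J}\Pi$ and $W_{m',J'}\Pi$ in $L^2(\widetilde\rho_a\,dg)$ is a linear combination of integrals \eqref{eq:spectrum} with
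\[
\mathcal L(g)=\tau\sum_{i\leq a}\big(m_ig(x_i)-m_i'g(x_i')\big).
\]
Here $m_i,m_i'\in\cM$ and $x_i,x_i'\in I_i^*$, while $m_a=m$, $m_a'=m'$, $x_a\in J^*$ and $x_a'\in(J')^*$. Put $u_i=(x_i-x_I)/\ell$ and $u_i'=(x_i'-x_I)/\ell$. If \eqref{eq:spectrum} is not zero, the support of $\widehat\Phi$ forces
\begin{equation}\label{eq:moments}
\Big|\sum_{i\leq a}\big(m_ip(u_i)-m_i'p(u_i')\big)\Big|\lesssim1/r_a
\end{equation}
for every polynomial $p$ of degree at most $2a-1$ with bounded coefficients. The polynomial
\[
p^0(u)=\prod_{i<a}\big((u-u_i)\cdot(u_a-u_i)\big)\big((u-u_i')\cdot(u_a-u_i')\big)
\]
has degree $2a-2$ and vanishes at $u_i$ and $u_i'$ for $i<a$. By separation, $p^0(u_a)\gtrsim1$. Taking in \eqref{eq:moments} the components of $p^0(u)(u-u_a')$, we get $K|u_a-u_a'|\lesssim1/r_a$. Taking $p=p^0$, we then get
\[
|m-m'|\lesssim1/r_a+K|u_a-u_a'|\lesssim1/r_a.
\]
Thus, given $(m,J)$, the number of pairs $(m',J')$ for which the inner product is not zero is
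\[
\lesssim\frac1{r_a}\Big(1+\frac{\ell}{Kr_a\delta_a}\Big)^s\lesssim L_a.
\]
By the Cauchy--Schwarz inequality and \eqref{eq:WE},
\[
\mathcal J_a\lesssim L_a\sum_{m,J}\int|W_{m,J}\Pi|^2\widetilde\rho_a\,dg\lesssim L_a\int G_{I,\delta_a}|\Pi|^2\rho_a\,dg=L_a\mathcal J_{a-1}.
\]
This proves \eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
All suprema in $\tau$ are over $[T,2T]$. Let
\[
\Theta(g)=1+\max_{\ell,\delta}\max_I\sup_\tau G_{I,\delta}(g,\tau)/Y_\ell,
\]
where $\ell,\delta,I$ are as in Lemma \ref{lem:square} and $\delta\geq T^{-4d}$. There are $O(\log^2T)$ pairs $(\ell,\delta)$, so that $\int_{\cB}\Theta\lessapprox1$. For $\ell_*\leq\ell\leq\ell_0$ let
\[
\Gamma_\ell(g)=\max\sup_\tau\prod_{a=1}^A|W_{I_a}(g,\tau)|^{1/A},
\]
the maximum being over all $I$ of side $\ell$ and all pairwise separated children $I_1,\ldots,I_A$ of $I$.

\emph{The decomposition.} Given $g$, $\tau$ and $I$, choose $I_1,I_2,\ldots$ successively, each maximizing $|W_{I'}|$ among the children separated from all the previous ones. A child separated from $I_1,\ldots,I_{A-1}$, if there is one, satisfies $|W_{I'}|\leq|W_{I_A}|\leq\Gamma_\ell$. The number of the other children is at most $(2D+5)^sA\leq B^\eps$. By \eqref{eq:refine},
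\[
|W_I|\leq B^\eps\max_{I'}|W_{I'}|+O(\Gamma_\ell).
\]
We iterate this from $I_0$ and stop as soon as the side is less than $\ell_*$, possibly at once. There are at most $\log_BT$ steps, and the final side $\ell'$ satisfies $1/T\leq\ell'<\ell_*$. Hence
\begin{equation}\label{eq:BG}
\sup_\tau|W_{I_0}|\lesssim T^\eps\Big(\max_{I\text{ of side }\ell'}\sup_\tau|W_I|+\sum_\ell\Gamma_\ell\Big),
\end{equation}
where the sum has $O(\log T)$ terms.

\emph{The smallest cubes.} If $K\geq T$, then trivially $|W_I|\lesssim K(T\ell')^s\leq KT^{s/2}$. If $K<T$, then $\ell'<K^{-1/2}$. Let $\delta$ be the largest dyadic number not exceeding $T^{-\eps}\min(\ell',1/K)$, so that $(\ell'/\delta)^s\lessapprox K^{s/2}$. By \eqref{eq:refine}, \eqref{eq:WE} and the Cauchy--Schwarz inequality,
\[
|W_I|^2\lessapprox K^{1+s/2}G_{I,\delta}\leq K^{1+s/2}Y_{\ell'}\Theta\leq2K^2T^s\Theta.
\]
In both cases the first term in \eqref{eq:BG} has integral $\lessapprox KT^{s/2}$.

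\emph{The terms $\Gamma_\ell$.} Here $K\geq\ell^{-2}\geq1$. Let $g\in\cB$ and $\Pi(\tau)=\prod_{a\leq A}W_{I_a}(g,\tau)$. Termwise differentiation gives $|\Pi^{(D)}|\lesssim K^D(KT^s)^A\leq K^DT^{4d/\eps}$. So, on an interval of length $T^{-\eps}/K$, the function $\Pi$ differs by $O(1)$ from a polynomial of degree less than $D$. By the equivalence of norms on such polynomials,
\[
\sup_\tau|\Pi|^2\lesssim KT^\eps\int_T^{2T}|\Pi|^2d\tau+1.
\]
We have $G_{I,\delta_a}\leq Y_\ell\Theta\leq2K(T\ell)^s\Theta$, and there are $O(\ell^{-s})$ choices of $I,I_1,\ldots,I_A$. Lemma \ref{lem:multi} therefore gives
\[
\int_{\cB}\Theta^{-A}\Gamma_\ell^{2A}dg\lesssim T^{(sA+1)\eps}(K^2T^s)^A\,\Xi+\ell^{-s},
\]
where
\[
\Xi=\frac{T}{r_A}K^{1-A}\ell^{s(A-1)}\max(1,\ell/r_A)^s.
\]
Since $T/r_A=\ell^{1-2A}$ and $1/K\leq\ell^2$,
\[
\Xi\leq\ell^{s(A-1)-1}\max(1,\ell/r_A)^s.
\]
If $A=2$, then $r_A=T\ell^3\geq\ell$, and so $\Xi\leq\ell^{s-1}\leq1$. If $A\geq3$, then $r_A\geq\ell^2$ gives $\Xi\leq\ell^{s(A-2)-1}\leq1$. Finally, by H\"older's inequality,
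\[
\int_{\cB}\Gamma_\ell\lesssim\Big(\int_{\cB}\Theta\Big)^{1/2}\Big(\int_{\cB}\Theta^{-A}\Gamma_\ell^{2A}\Big)^{1/(2A)}\lessapprox KT^{s/2}.\qedhere
\]
\end{proof}

\subsection{General hypersurfaces}
We call a function $\Psi$ on $\R$ a \emph{profile} if $\widehat\Psi$ is supported in $\{1/2\leq|\xi|\leq2\}$ and $\|\widehat\Psi\|_{C^{2D}}\leq1$. Each derivative of a profile is $O((1+|v|)^{-2D})$ at $v$. For a cube $Q$ we denote by $tQ$ the concentric cube with side multiplied by $t$.

\begin{lemma}\label{lem:hyper}
Fix a closed cube $Q\subset\R^d$ and $R\geq1$. Let $\varphi$ be a random real smooth function on $Q$, and let $\cE$ be an event on which $\|\varphi\|_{C^{2D}(Q)}\leq R$ and $|\nabla\varphi|\geq1/R$ on $Q$. Assume that $\mathbb P(\cE\cap\{j^D\varphi(y)\in E\})\leq R|E|$ for all $y\in Q$ and all Borel sets $E$. Then, uniformly in $\beta\in\R^d$, in the profile $\Psi$ and in $T^{1-\eps}\leq\lambda\leq T^{3d}$,
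\[
\mathbb E\Big[\chi_{\cE}\sup_f\sup_{T\leq\tau\leq2T}\Big|\sum_{n\in\Z^d}e(\beta\cdot n)f(n/\tau)\Psi\big(\lambda\varphi(n/\tau)\big)\Big|\Big]\lessapprox T^{s/2},
\]
where $f$ runs over the functions supported in $\frac34Q$ with $\|f\|_{C^{2D}}\leq1$.
\end{lemma}

\begin{proof}
\emph{Reduction to a polynomial graph.} Let $\sigma=T^{-\eps/2}$, and use a fixed smooth partition of unity at scale $\sigma$, which has $\lessapprox1$ relevant terms. We may then assume that $f$ is supported within $O(\sigma)$ of a given point $y_0\in Q$, and that $|\partial^\alpha f|\lesssim\sigma^{-|\alpha|}$ for $|\alpha|\leq2D$. Let $P$ be the Taylor polynomial of $\varphi$ at $y_0$ of degree $D$. On the support of $f$ we have $|\varphi-P|\lesssim\sigma^D\leq T^{-50d}$, so replacing $\varphi$ with $P$ changes the sum by $O(1)$. By hypothesis, we may then replace the expectation by the Lebesgue integral over the polynomials $P$ with $|\partial^\alpha P(y_0)|\leq R$ and $|\nabla P(y_0)|\geq1/R$.

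Splitting this set into $d$ parts and permuting the coordinates, we may assume that $|\partial_dP(y_0)|\geq1/(dR)$. Let $r_0>0$ be a small constant. If $|P(y_0)|>r_0$, the sum is $O(1)$ by the decay of $\Psi$. Let $\mathcal K$ be the compact set of the remaining $P$, and write $y=(x,z)\in\R^s\times\R$ and $y_0=(x_0,z_0)$. If $r_0$ is small enough, the implicit function theorem gives, for $P$ near $\mathcal K$ and $y$ in a fixed neighbourhood of $y_0$,
\[
P(x,z)=(z-\gamma(x))\,u(x,z),\qquad|u|\asymp|\partial_dP|\asymp1,
\]
with $\gamma$ and $u$ smooth in all the variables, including $P$. Let $g_P\in\cV$ be the Taylor polynomial of $\gamma$ at $x_0$.

The map $P\mapsto g_P$ is a submersion. Indeed, the derivative of $\gamma$ in the direction of a polynomial $p(x)$ is $-p(x)/\partial_dP(x,\gamma(x))$, and multiplication by a nonvanishing function is a bijection on jets of order $D$. Since $\mathcal K$ is compact, there is a fixed ball $\cB\subset\cV$ such that
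\begin{equation}\label{eq:push}
\int_{\mathcal K}h(g_P)\,dP\lesssim\int_{\cB}h(g)\,dg\qquad\text{for all measurable }h\geq0.
\end{equation}
The constants are uniform in $y_0\in Q$, since translations act on polynomials with determinant one.

\emph{Summation in the last variable.} Write $n=(n',n_d)$, $\beta=(\beta',\beta_d)$, $x=n'/\tau$ and $K=\lambda/T$. By the Poisson summation formula in $n_d$, our sum equals
\[
\sum_{n'\in\Z^s}e(\beta'\cdot n')\sum_{m\in\beta_d+\Z}\tau\int f(x,z)\Psi(\lambda P(x,z))e(m\tau z)\,dz.
\]
Insert $\Psi(\lambda P)=\int\widehat\Psi(\xi)e(\lambda\xi P)\,d\xi$, and let $R'$ be a large constant. If $|m|\notin[K/R',R'K]$, the phase $\lambda\xi P+m\tau z$ has $z$-derivative of size $\gtrsim\lambda+|m|T$, and its higher derivatives are $O(\lambda)$. Since $\sigma(\lambda+|m|T)\geq T^{1/2}(1+|m|)$, integration by parts shows that these $m$ contribute $O(1)$ in total.

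For the other $m$ we substitute $z=\gamma(x)+v/\lambda$. The term of the inner sum becomes $K^{-1}e(m\tau\gamma(x))\,a(x,m/K)$, where
\[
a(x,\mu)=\frac\tau T\int f\Big(x,\gamma(x)+\frac v\lambda\Big)\Psi\Big(v\,u\Big(x,\gamma(x)+\frac v\lambda\Big)\Big)e\Big(\frac{\mu\tau v}T\Big)dv.
\]
We have $|\partial_x^\alpha\partial_\mu^ja|\lesssim\sigma^{-|\alpha|}$ for $|\alpha|\leq D$ and $j\leq1$. Since $|\gamma-g_P|\lesssim T^{-50d}$ on the support of $a$, we may replace $\gamma$ with $g_P$ in the exponential, at a total cost $O(1)$.

Next insert $1=\sum_{I_0}w_{I_0}(x)$, with $I_0$ of side $\ell_0$; again there are $\lessapprox1$ relevant terms. On $I_0^*$, Taylor's formula gives
\[
a(x,\mu)=\sum_{|\alpha|<D}a_\alpha(\mu)\Big(\frac{x-x_{I_0}}{\ell_0}\Big)^\alpha+O(T^{-50d}),\qquad|a_\alpha|+|a_\alpha'|\lesssim1.
\]
The coefficients $a_\alpha$ depend on $f$, $P$ and $\tau$. We remove them by partial summation: for any numbers $X_m$,
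\[
\Big|\sum_ma_\alpha(m/K)X_m\Big|\lesssim\Big|\sum_mX_m\Big|+\int_{-R'}^{R'}\Big|\sum_{m\leq\mu K}X_m\Big|\,d\mu.
\]
The sums which remain are of the form $K^{-1}W_{I_0}(g_P,\tau)$, and they do not depend on $f$. The lemma now follows from \eqref{eq:push} and Proposition \ref{prop:model}.
\end{proof}

\section{Regularization of the characteristic function of a domain}\label{sec:reg}

From now on $F$ is nondegenerate of order $D$. For a nonempty $\Lambda\subseteq\{1,\ldots,k\}$ we write $F_\Lambda=(F_j)_{j\in\Lambda}$ and $k'=\#\Lambda$. We begin with a standard transversality argument.

\begin{lemma}\label{lem:trans}
Almost surely, for every $\Lambda$ and every rational affine subspace $L\subseteq\R^d$, the origin is a regular value of the restriction of $F_\Lambda$ to $L\cap U$.
\end{lemma}

\begin{proof}
By countability we may fix $\Lambda$, $L$, a closed cube $Q\subset U$ and $R$, and work on the event $\|F\|_{C^{2D}(Q)}\leq R$. Let $i=\dim L$. If the conclusion fails at $y\in L\cap Q$, then $F_\Lambda(y)=0$ and $\nabla_L(\theta\cdot F_\Lambda)(y)=0$ for some unit vector $\theta\in\R^{k'}$. Take an $r$-net of the set of pairs $(y,\theta)$ with $O(r^{-i-k'+1})$ elements. At some element of the net both quantities are $O(r)$. They consist of $k'+i$ orthonormal linear functionals of $j^DF(y)$, and this jet stays in a bounded set. So for each element of the net the probability is $O(r^{k'+i})$. The total probability is $O(r)$, and we let $r\to0$.
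\end{proof}

In particular, the solid ang les in Theorem \ref{thm:EM} exist almost surely at all points of $U$.

On $\R^{k'}$ let $H(z)=e^{z_1+\cdots+z_{k'}}$ if all $z_j\leq0$, and $H(z)=0$ otherwise, so that
\[
\widehat H(\zeta)=\prod_j(1-2\pi i\zeta_j)^{-1}.
\]
Fix an even $\psi\in C_c^\infty((-1,1))$ with $\psi=1$ on $[-1/2,1/2]$. Define $\kappa_\lambda$ by $\widehat{\kappa_\lambda}(\zeta)=\psi(|\zeta|/\lambda)$, and set $H_\lambda=H*\kappa_\lambda$.

Given $\Lambda$, a closed cube $Q\subset U$ and $R\geq1$, let $\cE(\Lambda,Q,R)$ be the event that $\|F\|_{C^{2D}(Q)}\leq R$ and $|\nabla(\theta\cdot F_\Lambda)|\geq1/R$ on $Q$ for all unit vectors $\theta$. On this event $j^DF(y)$ is bounded, and $j^D(\theta\cdot F_\Lambda)(y)$ is an orthogonal projection of it. Hence Lemma \ref{lem:hyper} applies to $\varphi=\theta\cdot F_\Lambda$, uniformly in $\theta$.

\begin{lemma}\label{lem:smooth}
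There is a constant $C$, depending only on $d$, such that the following holds almost surely on $\cE(\Lambda,Q,R)$. Let $f$ be smooth and supported in $\frac12Q$, and let $\cP$ be either $\R^d$ or a $d$-dimensional integer simplex. Then, as $T\to\infty$ through the powers of two, uniformly in $T\leq\tau\leq2T$,
\begin{gather}
\#\Big\{n\in\Z^d:\ n/\tau\in\tfrac12Q,\ \min_{j\in\Lambda}|F_j(n/\tau)|\leq T^{-d-1}\Big\}=O(T^{s/2+C\eps}),\label{eq:near}\\
\sum_{n\in\Z^d}\omega_{\cP}(n/\tau)f(n/\tau)\,(H-H_{T^{1-\eps}})\big(F_\Lambda(n/\tau)\big)=O(T^{s/2+C\eps}).\label{eq:smooth}
\end{gather}
\end{lemma}

\begin{proof}
If nonnegative random variables $X_T$ satisfy $\mathbb EX_T\lesssim T^{s/2+C\eps}$, then the series $\sum_TT^{-s/2-(C+1)\eps}X_T$ over the powers of two converges almost surely. There are countably many $\cP$. So it suffices to fix $\cP$, to take the suprema of the absolute values of the left-hand sides over $\tau$ and over $\|f\|_{C^{2D}}\leq1$, and to show that their expectations on the event are $\lessapprox T^{s/2}$. Put $\lambda_0=T^{1-\eps}$. Below, $\lambda$ runs over the numbers $2^i\lambda_0$ with $i\geq0$.

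\emph{Points near the boundary.} Let $\Phi\geq0$ satisfy $\Phi\geq1$ on $[-1,1]$ and $\widehat\Phi\in C_c^\infty(\R)$. Decomposing its Fourier transform with $\psi$, we obtain
\[
\Phi(T^{d+1}z)=O(T^{-d})+\sum_{\lambda\lesssim T^{d+1}}\Psi_\lambda(\lambda z),
\]
where $\widehat{\Psi_\lambda}(\xi)=\lambda T^{-d-1}\widehat\Phi(\lambda T^{-d-1}\xi)(\psi(\xi/2)-\psi(\xi))$. The $\Psi_\lambda$ are bounded multiples of profiles. Now \eqref{eq:near} follows from Lemma \ref{lem:hyper} with $\varphi=F_j$, $\beta=0$ and a nonnegative cutoff equal to $1$ on $\frac12Q$.

\emph{The highest frequencies.} The function $H$ is bounded, and it is Lipschitz in each open orthant. Hence $|H(z-v)-H(z)|\lesssim|v|(1+1/\min_j|z_j|)$, and so
\[
|H(z)-H_\lambda(z)|\lesssim\lambda^{-1}\big(1+1/\min_j|z_j|\big).
\]
This difference is also bounded. Let $\lambda_1$ be the largest value of $\lambda$ not exceeding $T^{3d}$. The contribution of $H-H_{\lambda_1}$ to \eqref{eq:smooth} is then at most $O(1)$ plus a constant times the left-hand side of \eqref{eq:near}. It remains to treat the $O(\log T)$ differences $H_{2\lambda}-H_\lambda$ with $\lambda<\lambda_1$.

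\emph{The corner.} Fourier inversion in polar coordinates gives
\begin{equation}\label{eq:polar}
(H_{2\lambda}-H_\lambda)(z)=\int_{S^{k'-1}}b_\lambda(\theta)\Psi_{\lambda,\theta}(\lambda\,\theta\cdot z)\,d\theta,\qquad b_\lambda(\theta)=\lambda^{k'}|\widehat H(\lambda\theta)|,
\end{equation}
where $\widehat{\Psi_{\lambda,\theta}}$ vanishes for $\xi\leq0$ and
\[
\widehat{\Psi_{\lambda,\theta}}(\xi)=\frac{\widehat H(\lambda\xi\theta)}{|\widehat H(\lambda\theta)|}\,\xi^{k'-1}\big(\psi(\xi/2)-\psi(\xi)\big)\qquad\text{for }\xi>0.
\]
The formula for $\widehat H$ shows that the $\Psi_{\lambda,\theta}$ are bounded multiples of profiles, and that
\[
\int b_\lambda(\theta)\,d\theta\lesssim\int_{|\zeta|\leq2\lambda}|\widehat H(\zeta)|\,d\zeta\lesssim(\log T)^{k'}.
\]

\emph{The simplex.} The function $\omega_{\cP}$ is constant on the relative interior of each face of $\cP$. So it is a linear combination of finite products of characteristic functions of half-spaces $\{u\cdot y\leq c\}$ with $u\in\Z^d$. For $n/\tau\in Q$ and a large constant $c'$,
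\[
\chi_{\{u\cdot n\leq c\tau\}}=\int_{-1/2}^{1/2}\Big(\sum_{-c'T\leq j\leq c\tau}e(-j\xi)\Big)e(\xi\,u\cdot n)\,d\xi,
\]
and the inner sum is $O(\min(T,1/|\xi|))$. Consequently there is a positive measure $\mu_T$ on $\R^d$, independent of $\tau$ and of total mass $O(T^\eps)$, such that
\begin{equation}\label{eq:complete}
\Big|\sum_n\omega_{\cP}(n/\tau)X_n\Big|\leq\int\Big|\sum_ne(\beta\cdot n)X_n\Big|\,d\mu_T(\beta)
\end{equation}
for every sequence $X_n$ supported in $\tau Q$. For $\cP=\R^d$ take the unit mass at $0$.

We apply \eqref{eq:complete}, then \eqref{eq:polar}, and then Lemma \ref{lem:hyper} for each $\beta$, $\theta$ and $\lambda$. This proves \eqref{eq:smooth}.
\end{proof}

The last lemma shows that the regularization hardly changes the terms of the Euler--MacLaurin formula.

\begin{lemma}\label{lem:faces}
Let $F$ satisfy the conclusion of Lemma \ref{lem:trans}, let $f\in C_c^\infty(U)$, and let $E$ be either $\R^d$ or an integer simplex of any dimension. For every $\alpha$ there is a number $c_\alpha$ such that, for every $r$,
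\[
\int_E\partial^\alpha\big(f\cdot H_\lambda(F_\Lambda)\big)=c_\alpha+O(\lambda^{-r})\qquad\text{as }\lambda\to\infty.
\]
Moreover $c_0=\int_Ef\cdot H(F_\Lambda)$.
\end{lemma}

\begin{proof}
We claim that
\[
V(x,z)=\int_Ef(y+x)H\big(F_\Lambda(y+x)-z\big)\,dy
\]
is smooth near $(0,0)\in\R^d\times\R^{k'}$. By a partition of unity we may restrict $y$ to a small neighbourhood of a point $y_0\in E\cap U$. Let $E'$ be the face of $E$ which contains $y_0$ in its relative interior, and let $\Lambda'=\{j\in\Lambda:F_j(y_0)=0\}$. In suitable affine coordinates, $E$ coincides near $y_0$ with $\R^i\times[0,\infty)^{i'}$, the first factor corresponding to $E'$. By Lemma \ref{lem:trans}, applied to the affine hull of $E'$, we can replace $\#\Lambda'$ of the first $i$ coordinates with the functions $F_j(y+x)-z_j$, $j\in\Lambda'$. This change of variables depends smoothly on $(x,z)$. It makes the domain of integration fixed and the integrand smooth, and the claim follows.

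Let $\chi(z)$ be a cutoff equal to $1$ near $0$, with small support. All derivatives of $(1-\chi)\kappa_\lambda$ have $L^1$ norm $O(\lambda^{-r})$. Hence the integral in the statement equals
\[
\int\partial_x^\alpha V(0,z)\chi(z)\kappa_\lambda(z)\,dz+O(\lambda^{-r}).
\]
Since $\widehat{\kappa_\lambda}=1$ for $|\zeta|\leq\lambda/2$, Parseval's identity shows that this is $\partial_x^\alpha V(0,0)+O(\lambda^{-r})$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:EM} and \ref{thm:quad}}\label{sec:proofs}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:EM}]
Choose $\eps\leq1/10$ with $C\eps\leq\eta$, where $C$ is the constant of Lemma \ref{lem:smooth}. This determines $D=D(d,\eta)$. Almost surely, the conclusion of Lemma \ref{lem:trans} holds, and so does that of Lemma \ref{lem:smooth} for all $\Lambda$, all rational cubes $Q$ and all integers $R$ for which $\cE(\Lambda,Q,R)$ occurs. Fix such an $F$.

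By a partition of unity we may assume that $f$ is supported in a small neighbourhood of a point $y_0\in U$. By additivity we may assume that $\cP$ is a simplex. If some $F_j(y_0)>0$, there is nothing to prove. If all $F_j(y_0)<0$, the statements follow from the Poisson summation formula and Theorem \ref{thm:flat}. Otherwise let $\Lambda=\{j:F_j(y_0)=0\}$. By Lemma \ref{lem:trans} with $L=\R^d$, there are $Q$ and $R$ such that $y_0$ is interior to $\frac12Q$, the event $\cE(\Lambda,Q,R)$ occurs, and $F_j<0$ on $Q$ for $j\notin\Lambda$. We may assume that $f$ is supported in $\frac12Q$.

Let $T$ be a power of two with $T\leq\tau\leq2T$, let $\lambda=T^{1-\eps}$, and set
\[
\widetilde f=f\exp\Big(-\sum_{j\in\Lambda}F_j\Big),\qquad f_\lambda=\widetilde f\cdot H_\lambda(F_\Lambda).
\]
Then $f\chi_\Omega=\widetilde f\cdot H(F_\Lambda)$, and $\|f_\lambda\|_{C^r}=O(\lambda^r)$ for every $r$. Take $r\geq d/\eps$, so that $(\lambda/T)^r\leq T^{-d}$.

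By \eqref{eq:smooth} with $\cP=\R^d$,
\[
\sum_{n\in\Z^d\cap\tau\Omega}f(n/\tau)=\sum_{n\in\Z^d}f_\lambda(n/\tau)+O(T^{s/2+\eta}).
\]
For $\nu\neq0$ we have $\widehat{f_\lambda}(\tau\nu)=O((\lambda/(T|\nu|))^r)$. Hence, by the Poisson summation formula and Lemma \ref{lem:faces},
\[
\sum_{n\in\Z^d}f_\lambda(n/\tau)=\tau^d\int f_\lambda+O(1)=\tau^d\int_\Omega f+O(1).
\]
This proves Theorem \ref{thm:main}.

Now let $\tau=N$ be an integer. On the support of $f$ we have $\omega_{\cP\cap\Omega}=\omega_{\cP}\chi_\Omega$, except where some $F_j$ with $j\in\Lambda$ vanishes. So \eqref{eq:near} and \eqref{eq:smooth} give
\[
S_N(f,\cP\cap\Omega)=S_N(f_\lambda,\cP)+O(N^{-(d+1)/2+\eta}).
\]
By Theorem \ref{thm:flat},
\[
S_N(f_\lambda,\cP)=\int_{\cP}f_\lambda+\sum_{0<j\leq r/2}\gamma_j(f_\lambda)N^{-2j}+O(N^{-d}).
\]
By Lemma \ref{lem:faces}, $\int_{\cP}f_\lambda=\int_{\cP\cap\Omega}f+O(N^{-d})$ and $\gamma_j(f_\lambda)=\gamma_j+O(N^{-d})$, with numbers $\gamma_j$ independent of $N$. The terms with $2j\geq(d+1)/2$ go into the remainder, and Theorem \ref{thm:EM} is proved.
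\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For each $y$, the linear map which sends a polynomial of degree at most $D$ to its jet of order $D$ at $y$ is invertible, with determinant independent of $y$. In (i), conditioning on the $X_\alpha$ with $|\alpha|>D$ therefore shows that $F$ is nondegenerate of every order $D$. Apply Theorem \ref{thm:main} with $\eta=1,1/2,1/3,\ldots$ and with $f=1$ on $\Omega$. In (ii), argue in the same way with coefficients uniformly distributed in an arbitrarily large cube.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quad}]
The matrix of the system is a Vandermonde matrix with distinct nodes $4^{-i}$, so the $c_i$ exist. Insert the expansion of Theorem \ref{thm:EM} into $\sum_ic_iS_{2^iN}(f,\cP\cap\Omega)$. The coefficient of $N^{-2j}$ is $\gamma_j\sum_ic_i4^{-ij}=0$.
\end{proof}

\section{Appendix A: Some facts on o-minimal structures, splines and faces}

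The following consequence of known results was used in Section \ref{sec:max}. A function has constant sign on an interval if it is positive, negative or identically zero there.

\begin{lemma}\label{lem:omin}
Let $q(p,z,u)$ be a real semialgebraic function on $\R^a\times\R\times\R^s$ which is integrable in $u$ for all $(p,z)$, and let $V_p(z)=\int q(p,z,u)\,du$. For every $r$ there is a number $c$ with the following property. For each $p$ there is a set $Z_p\subset\R$ with at most $c$ elements such that, on each component of $\R\setminus Z_p$, the function $V_p$ is of class $C^r$ and $V_p',\ldots,V_p^{(r)}$ have constant sign.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.3]{CM}, which extends \cite{CLR}, the function $(p,z)\mapsto V_p(z)$ is a finite sum of finite products of globally subanalytic functions and of logarithms of positive such functions. Hence it is definable in the structure $\R_{\mathrm{an},\exp}$, which is o-minimal \cite{DMM}. Let $Z_p$ be the set of points having no neighbourhood on which $V_p$ is of class $C^r$ with derivatives of constant sign. These sets form a definable family. Each of them is finite by the $C^r$ cell decomposition theorem, and their cardinalities are bounded by the uniform finiteness theorem; see \cite[Chapters 3 and 7]{vdD}.
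\end{proof}

Next we justify \eqref{eq:refine}. In one variable, $\chi_{[0,1]}(x)=\chi_{[0,1]}(2x)+\chi_{[0,1]}(2x-1)$ almost everywhere. Convolving $D+2$ copies of this identity gives
\[
w(x)=2^{-D-1}\sum_{j=0}^{D+2}\binom{D+2}{j}w(2x-j).
\]
The coefficients with even $j$ sum to $1$, and so do those with odd $j$. Thus \eqref{eq:refine} holds for $\delta=\ell/2$, with $c_{I,J}\geq0$ and $\sum_Ic_{I,J}=1$. Both properties are preserved by iteration and by tensor products.

Finally we explain the last sentence of Theorem \ref{thm:flat}. After an affine change of variables $\cP$ is the standard simplex. By \cite[Definition 28 and Theorem 36]{BCGGM}, each $\gamma_j$ is a linear combination of compositions $T_1\cdots T_d$. The operator $T_h$ either integrates in $x_h$ from $0$ to $1-x_1-\cdots-x_{h-1}$, or evaluates a derivative in $x_h$ at one of these two endpoints. Move all derivatives onto $f$, by the chain rule and the rule for differentiating an integral. This yields a linear combination of terms $T_1'\cdots T_d'\partial^\alpha f$, in which each $T_h'$ is such an integration or a plain evaluation at an endpoint. By induction on $d$, each composition $T_1'\cdots T_d'$ is a multiple, possibly zero, of the integral over a face.

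\end{document}
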